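\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Covering Radius of Even, Unimodular Lattices]{A Depth Formula for Holes and the Covering Radius of Even, Unimodular Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a formula for the depth of a deep hole of a positive-definite, even, unimodular lattice of rank $n$. It comes from the residue theorem and consists of an explicit main term minus a non-negative rest term.

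It follows that such a lattice has covering radius at most $\sqrt{n/8}$, as conjectured by Alahmadi, Deza, Dutour Sikiri\'c and Sol\'e. The same bound holds for the dual of any even lattice and is attained in every rank. We also derive sharp bounds for odd lattices and for the conformal weights of the twisted modules of holomorphic lattice vertex operator algebras.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In 1982 Conway, Parker and Sloane proved that the Leech lattice has covering radius $\sqrt{2}$ \cite{CPS82}. Borcherds later gave a conceptual argument in Lorentzian space \cite{Bor85}. Here, the covering radius $\mu(L)$ of a lattice $L$ is the largest distance of a point in $L\otimes_\Z\R$ from $L$, and the points at this distance are the deep holes. Much less is known about other even, unimodular lattices. Alahmadi, Deza, Dutour Sikiri\'c and Sol\'e enumerated the Delaunay polytopes of $16$ of the $23$ Niemeier lattices with roots by computer \cite{ADDS19}. The largest value of $\mu(L)^2$ they found is $3$. Their computations led them to conjecture that $\mu(L)^2\leq n/8$ for all even, unimodular lattices of rank $n$.

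Upper bounds in arbitrary rank come from the theory of stable lattices. Regev and Stephens-Davidowitz showed that $\mu(L)=O(\sqrt{n}\log n)$ for these \cite{RS24} (see \cite{LRR26} for recent progress). Because of the example $\Z^n$, no bound for all stable lattices can be smaller than $\sqrt{n}/2$, the value considered by Shapira and Weiss \cite{SW16}. To get below it one has to use that the lattice is even. Our main result is the conjecture, in a more general form.
\begin{thm*}[Theorems~\ref{thm:main} and \ref{thm:even}]
Let $L$ be a positive-definite, even lattice of rank $n$ with dual lattice $L'$. Then
\begin{equation*}
\mu(L')^2\leq\frac{n}{8},
\end{equation*}
and equality holds if $L$ contains $n$ pairwise orthogonal roots. In particular, for every positive multiple $n$ of $8$ the largest covering radius of an even, unimodular lattice of rank $n$ is $\sqrt{n/8}$.
\end{thm*}

The form of the depth formula below is modelled on the work of M\"oller and Scheithauer on generalised deep holes \cite{MS23}. They regard a hole $d$ as an automorphism $\sigma_d$ of a lattice vertex operator algebra and combine the character of the corresponding cyclic orbifold with an Eisenstein series of weight $2$. The residue theorem then gives an identity in which all unknown terms have the same sign, and hence a sharp inequality.

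For the covering radius the orbifold by $\sigma_d$ itself does not suffice. All multiples of $d$ appear at the cusps of the relevant modular curve, so that the residue theorem only controls an average of their depths. We instead take $N$ copies of the lattice and bring in their cyclic permutation. This replaces the modular curve by a sphere with three special points. At two of them we see only the depth of $d$, and the contribution of the third can be estimated independently of the lattice.

Write $\delta_L(d)$ for the squared distance of $d$ from $L$. We call $d$ \emph{balanced of length $N$} if $N$ shortest vectors of $d+L$ sum to zero, repetitions being allowed. Every deep hole is balanced for some $N$.
\begin{thm*}[Theorem~\ref{thm:depth}]
Let $L$ be a positive-definite, even, unimodular lattice of rank $n$ and let $d$ be balanced of length $N\geq2$. Then
\begin{equation*}
\delta_L(d)=\frac{n}{2N^2}\left\lfloor\frac{N^2}{4}\right\rfloor-\frac{R}{N}
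\end{equation*}
with a rest term $R\geq0$ that counts the zeros of a certain theta series.
\end{thm*}
The terms of this theta series carry roots of unity, and the essential point is that it does not vanish identically. For a balanced point of an even lattice these roots of unity are all equal to $1$ in the leading coefficient.

For odd lattices the bound has to be corrected by the minimal norm $\sigma(L)$ of a characteristic covector, which is zero exactly when $L$ is even.
\begin{thm*}[Theorem~\ref{thm:odd}]
Let $L$ be a positive-definite, integral lattice of rank $n$. Then $\mu(L')^2\leq(n+\sigma(L))/8$. For unimodular lattices this is best possible for every pair $(n,\sigma(L))$ that occurs.
\end{thm*}

Finally, we return to vertex operator algebras.
\begin{thm*}[Theorem~\ref{thm:voa}]
Let $L$ be a positive-definite, even, unimodular lattice of rank $n$. Then the largest conformal weight of an irreducible $g$-twisted $V_L$-module, as $g$ runs through the finite-order automorphisms of $V_L$, is $n/16$.
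\end{thm*}

Several ingredients of the proof are known from other contexts. For $N=2$ the depth formula is the classical valence formula, and the argument is of the kind used by Elkies for characteristic vectors \cite{Elk95}. The hypergeometric periods of Section~\ref{sec:hyper} occur in the four-point functions of twist fields \cite{DFMS87} and in the R\'enyi entropies of two intervals \cite{CCT09}. They define a modular embedding of the type studied by Cohen and Wolfart \cite{CW90}, and valence formulae along such embeddings appear in \cite{MZ16}. What is new here is the choice of a characteristic attached to a hole of arbitrary order, the non-vanishing of the resulting theta series and the application to coverings.

\subsection*{Outline}
In Section~\ref{sec:lat} we show that deep holes are balanced and recall how to pass from even lattices to even, unimodular ones.

In Section~\ref{sec:mf} we attach a theta series in several variables to a balanced point and describe the curve to which it will be restricted.

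In Section~\ref{sec:depth} we prove the depth formula.

In Section~\ref{sec:cov} we deduce the bounds on covering radii and conformal weights.

\subsection*{Notation}
All lattices are positive-definite. We write $x^2=(x,x)$ for the norm of a vector, $L_\R=L\otimes_\Z\R$, and $\vol(L)$ for the covolume of $L$. A root is a vector of norm $2$. We set $e(x)=\exp(2\pi\ii x)$ and denote the upper half-plane by $H$. Logarithms and powers are principal values.

\section{Lattices}\label{sec:lat}
This section contains the elementary facts about lattices that we shall need. A general reference is \cite{CS99}.

\subsection{Deep Holes}
Let $L\neq\{0\}$ be a lattice and $d\in L_\R$. The \emph{depth} of $d$ and its set of minimal vectors are
\begin{equation*}
\delta_L(d):=\min_{\lambda\in d+L}\lambda^2,\qquad X(d):=\{\lambda\in d+L\,|\,\lambda^2=\delta_L(d)\}.
\end{equation*}
The maximum of $\delta_L$ is $\mu(L)^2$, and $d$ is a deep hole if $\delta_L(d)=\mu(L)^2$.

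\begin{defi}[Balanced Point]
The point $d$ is called \emph{balanced of length $N$} if there are vectors $a_0,\ldots,a_{N-1}\in X(d)$, not necessarily distinct, with $a_0+\ldots+a_{N-1}=0$.
\end{defi}

\begin{prop}\label{prop:balanced}
A deep hole $d$ of an integral lattice $L$ is balanced of some length $N\geq2$.
\end{prop}
\begin{proof}
Let $h\in L_\R$ be non-zero. For small $\varepsilon>0$ we have
\begin{equation*}
\delta_L(d+\varepsilon h)=\min_{\lambda\in X(d)}(\lambda+\varepsilon h)^2=\delta_L(d)+\varepsilon^2h^2+2\varepsilon\min_{\lambda\in X(d)}(\lambda,h).
\end{equation*}
Since $\delta_L(d)$ is maximal, $(\lambda,h)<0$ for some $\lambda\in X(d)$. As $h$ was arbitrary, $0$ is an interior point of the convex hull of $X(d)$.

Fix $\lambda\in X(d)$. The lattice vectors $\alpha=\lambda'-\lambda$ with $\lambda'\in X(d)$ then span $L_\R$, and they satisfy $2(\lambda,\alpha)=-\alpha^2\in\Z$. Hence $X(d)\subseteq L\otimes_\Z\Q$. The system
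\begin{equation*}
\sum_{\lambda\in X(d)}p_\lambda\lambda=0,\qquad\sum_{\lambda\in X(d)}p_\lambda=1,\qquad p_\lambda\geq0
\end{equation*}
has rational coefficients and a real solution. So it has a rational solution, and we clear denominators. Finally $N\geq2$ because $0\notin X(d)$.
\end{proof}

The following observation is the source of the difference between even and odd lattices.
\begin{lem}\label{lem:even}
Let $L$ be even and $\lambda,\lambda'\in X(d)$. Then $(\lambda'-\lambda,\lambda)\in\Z$.
\end{lem}
\begin{proof}
From $\lambda'^2=\lambda^2$ we get $(\lambda'-\lambda,\lambda)=-(\lambda'-\lambda)^2/2$, and $\lambda'-\lambda\in L$.
\end{proof}

\subsection{Unimodular Sublattices}
The next statement is a version of Zarhin's trick (cf.\ \cite{OS12} for integral lattices).
\begin{prop}\label{prop:zarhin}
Let $L$ be an even lattice of rank $n$. Then $(L')^8$ contains an even, unimodular lattice of rank $8n$.
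\end{prop}
\begin{proof}
Choose an integer $l>1$ such that $ly^2\in2\Z$ for all $y\in L'$, and write $l-1$ as a sum of four squares. Multiplication by the corresponding quaternion is an integral $4\times4$ matrix $M$ with $M^TM=(l-1)I$. It acts on $(L')^4$, and we define
\begin{equation*}
\Lambda:=\{(y,My+x)\,|\,y\in(L')^4,\ x\in L^4\}\subseteq(L')^8.
\end{equation*}
The vector $(y,My+x)$ has norm $ly^2+2(My,x)+x^2\in2\Z$. Moreover, $\vol(\Lambda)=\vol(L')^4\vol(L)^4=1$.
\end{proof}

\section{Modular Forms}\label{sec:mf}
We now construct the theta series of a balanced point and determine its transformation behaviour. Then we collect some properties of hypergeometric functions.

\subsection{Theta Series of a Balanced Point}\label{sec:theta}
Let $L$ be an even, unimodular lattice of rank $n>0$. Recall that $8\mid n$. Let $d$ be balanced of length $N\geq2$ and fix a tuple $a=(a_0,\ldots,a_{N-1})\in X(d)^N$ with sum zero. We define
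\begin{equation*}
W:=\{x\in L_\R^N\,|\,x_0+\ldots+x_{N-1}=0\},\qquad K:=L^N\cap W.
\end{equation*}
Then $K$ is an even lattice of full rank in $W$, and $a+K$ consists of all tuples in $(d+L)^N$ with sum zero.

Let $P$ be the cyclic shift $(Px)_j=x_{j+1}$, with indices taken modulo $N$, and let $D:=P-1$. The adjoint of $D$ is $D^T=P^{-1}-1=-P^{-1}D$. On $W$ the operator $P$ has the eigenvalues $e(k/N)$ for $0<k<N$, each with multiplicity $n$. In particular, $D$ is invertible on $W$. Put $m:=\lfloor N/2\rfloor$. We obtain an orthogonal, $D$-invariant decomposition
\begin{equation*}
W=W_1\oplus\ldots\oplus W_m
\end{equation*}
where $W_k$ belongs to the eigenvalues $e(\pm k/N)$. Its dimension $n_k$ is $2n$ if $k<N/2$ and $n$ if $k=N/2$. We write $\|x\|_k^2$ for the norm of the component of $x\in W$ in $W_k$. Since $D^TD=2-P-P^{-1}$, we have
\begin{equation}\label{eq:scale}
\|Dx\|_k^2=s_k^2\|x\|_k^2\qquad\text{with}\qquad s_k:=2\sin(\pi k/N).
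\end{equation}

\begin{lem}\label{lem:dual}
The dual lattice of $K$ in $W$ is $K'=D^{-1}K$. Furthermore, $a\in K'$ and $\vol(K)=\prod_{k=1}^ms_k^{n_k/2}$.
\end{lem}
\begin{proof}
Every tuple in $L^N$ with sum zero is the sequence of cyclic differences of a tuple in $L^N$, so that $K=D^TL^N$. Hence $y\in W$ lies in $K'$ if and only if $(Dy,x)\in\Z$ for all $x\in L^N$. As $L$ is unimodular, this means $Dy\in K$. The entries $a_{j+1}-a_j$ of $Da$ are in $L$, which shows $a\in K'$. Finally, $\vol(K)^2=\vol(K)/\vol(K')=|\det(D|_W)|=\prod_ks_k^{n_k}$.
\end{proof}

We set $c:=D^{-1}a\in W$ and define for $\tau=(\tau_1,\ldots,\tau_m)\in H^m$
\begin{equation*}
\theta(\tau):=\sum_{\alpha\in K}e((\alpha,c))\exp\Big(\pi\ii\sum_{k=1}^m\frac{\tau_k}{s_k}\|a+\alpha\|_k^2\Big).
\end{equation*}
The series converges absolutely and locally uniformly. The vector $c$ is chosen such that Poisson summation reproduces the series.

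\begin{prop}\label{prop:poisson}
With $\xi:=e((a,c))$ we have
\begin{equation*}
\theta(-1/\tau_1,\ldots,-1/\tau_m)=\xi\prod_{k=1}^m(-\ii\tau_k)^{n_k/2}\;\theta(\tau).
\end{equation*}
\end{prop}
\begin{proof}
Write $\theta(\tau)=\sum_{\alpha\in K}f(\alpha)$ where $f\colon W\to\C$ is the summand above. Its Fourier transform $\hat{f}(y)=\int_Wf(x)e((x,y))\,dx$ is
\begin{equation*}
\hat{f}(y)=e(-(a,c+y))\prod_{k=1}^m\Big(\frac{-\ii\tau_k}{s_k}\Big)^{-n_k/2}\exp\Big(-\pi\ii\sum_{k=1}^m\frac{s_k}{\tau_k}\|c+y\|_k^2\Big),
\end{equation*}
and $\theta(\tau)=\vol(K)^{-1}\sum_{y\in K'}\hat{f}(y)$. By Lemma~\ref{lem:dual} the powers of $s_k$ in the product cancel against $\vol(K)$, and $\beta:=Dy$ runs through $K$. Equation~\eqref{eq:scale} gives $s_k\|c+y\|_k^2=\|a+\beta\|_k^2/s_k$. Moreover,
\begin{equation*}
-(a,y)=-(c,D^Ty)=(c,P^{-1}\beta)=(Pc,\beta)=(c,\beta)+(a,\beta),
\end{equation*}
and $(a,\beta)\in\Z$ because $a\in K'$. Therefore
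\begin{equation*}
\theta(\tau)=\xi^{-1}\prod_{k=1}^m(-\ii\tau_k)^{-n_k/2}\sum_{\beta\in K}e((\beta,c))\exp\Big(-\pi\ii\sum_{k=1}^m\frac{\|a+\beta\|_k^2}{s_k\tau_k}\Big).\qedhere
\end{equation*}
\end{proof}

Next we describe the terms of lowest order. Let
\begin{equation*}
\rho:=a^2/2=N\delta_L(d)/2.
\end{equation*}
\begin{prop}\label{prop:leading}
Let $\alpha\in K$. Then $\nu(\alpha):=(a+\alpha)^2/2-\rho$ is a non-negative integer. If $\nu(\alpha)=0$, then $e((\alpha,c))=1$.
\end{prop}
\begin{proof}
We have $\nu(\alpha)=(a,\alpha)+\alpha^2/2\in\Z$ because $a\in K'$ and $K$ is even. The entries $\lambda_j$ of $\lambda:=a+\alpha$ lie in $d+L$. Hence $\nu(\alpha)\geq0$, with equality if and only if all $\lambda_j$ are in $X(d)$.

The equation $Dc=a$ gives $c_j=c_0+a_0+\ldots+a_{j-1}\in c_0+ja_0+L$ for $0\leq j<N$. Since the $\alpha_j$ lie in $L$ and sum to zero, we obtain
\begin{equation*}
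(\alpha,c)=\sum_{j=0}^{N-1}j\,(\alpha_j,a_0)\mod1.
\end{equation*}
If $\nu(\alpha)=0$, then $(\alpha_j,a_0)=(\lambda_j-a_0,a_0)-(a_j-a_0,a_0)$ is an integer by Lemma~\ref{lem:even}.
\end{proof}

\subsection{Hypergeometric Functions}\label{sec:hyper}
We shall restrict $\theta$ to a curve in $H^m$ parametrised by quotients of hypergeometric functions. Let
\begin{equation*}
U:=\C\setminus[1,\infty),\qquad\Omega:=U\cap(1-U)=\C\setminus\big((-\infty,0]\cup[1,\infty)\big).
\end{equation*}
For $0<\kappa\leq1/2$ the function $F_\kappa(z):={}_2F_1(\kappa,1-\kappa;1;z)$ is holomorphic on $U$ and is given there by Euler's integral (\cite{AS64}, 15.3.1)
\begin{equation}\label{eq:euler}
F_\kappa(z)=\frac{\sin(\pi\kappa)}{\pi}\int_0^1x^{-\kappa}(1-x)^{\kappa-1}(1-zx)^{-\kappa}\,dx.
\end{equation}

\begin{prop}\label{prop:hyper}
Let $0<\kappa\leq1/2$ and $s=2\sin(\pi\kappa)$.
\begin{enumerate}
\item\label{item:h1} $F_\kappa$ has no zeros in $U$, and $t_\kappa(z):=\ii F_\kappa(1-z)/F_\kappa(z)$ maps $\Omega$ to $H$. It satisfies $t_\kappa(1-z)=-1/t_\kappa(z)$.
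\item\label{item:h2} There is a holomorphic function $u_\kappa$ on $U$ with $u_\kappa(0)\in\R$ such that
\begin{equation*}
2\pi\ii\,t_\kappa(z)/s=\log z+u_\kappa(z)
\end{equation*}
for $z\in\Omega$. Moreover, $\log|z|+\Re u_\kappa(z)<0$ for all $z\in U\setminus\{0\}$.
\item\label{item:h3} As $z\to\infty$ in $\Omega$, we have $\log|F_\kappa(z)|/\log|z|\to-\kappa$ and $\Im t_\kappa(z)\geq C/\log|z|$ for some constant $C>0$.
\end{enumerate}
\end{prop}
\begin{proof}
We omit the index $\kappa$.

\eqref{item:h1} For real $z<1$ the integral \eqref{eq:euler} is positive. By complex conjugation it remains to treat $\Im z>0$. Then $\varphi:=\arg z$ and $\varphi':=-\arg(1-z)$ are two angles of the triangle with vertices $0$, $1$ and $z$, so that $\varphi+\varphi'<\pi$. For $0<x<1$ the point $1-zx$ lies on the segment from $1$ to $1-z$. Hence the integrand of \eqref{eq:euler} lies in the convex sector $0<\arg<\kappa\varphi'$, and so does $F(z)$. In particular $F(z)\neq0$. In the same way $-\kappa\varphi<\arg F(1-z)<0$. The argument of $F(1-z)/F(z)$ therefore lies strictly between $-\pi/2$ and $0$, which means $t(z)\in H$. The functional equation is clear.

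\eqref{item:h2} By \cite{AS64}, 15.3.10, we have for $z\in\Omega$ with $|z|<1$
\begin{equation*}
F(1-z)=-\frac{s}{2\pi}\big(F(z)\log z+B(z)\big)
\end{equation*}
where $B$ is a power series with real coefficients that converges for $|z|<1$. The function $F(1-z)$ solves a hypergeometric differential equation and so continues analytically along every path in $\C\setminus\{0,1\}$. Hence $B$ continues along every path in $U\setminus\{0\}$. The fundamental group of this domain is generated by a small loop around $0$, along which $B$ is single-valued. Thus $B$ is holomorphic on $U$, and we put $u:=B/F$.

The function $\log|z|+\Re u(z)$ is harmonic on $U\setminus\{0\}$. On the dense subset $\Omega$ it equals $-2\pi\Im t(z)/s<0$. By the maximum principle it is negative everywhere.

\eqref{item:h3} Let $\pm$ be the sign of $\Im z$. Then $\log(z-1)=\log(-z)\pm\pi\ii+O(1/|z|)$. If $\kappa<1/2$, then \cite{AS64}, 15.3.7, gives
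\begin{equation*}
F(z)=\frac{\Gamma(1-2\kappa)}{\Gamma(1-\kappa)^2}(-z)^{-\kappa}\big(1+O(|z|^{2\kappa-1})\big).
\end{equation*}
It follows that $F(1-z)/F(z)=\exp(\mp\pi\ii\kappa)+o(1)$, so that $\Im t(z)\to\cos(\pi\kappa)>0$. If $\kappa=1/2$, then \cite{AS64}, 15.3.13, gives
\begin{equation*}
F(z)=\frac{1}{\pi}(-z)^{-1/2}\log(-16z)\big(1+O(1/|z|)\big).
\end{equation*}
Hence $F(1-z)/F(z)=\mp\ii+\pi/\log(-16z)+O(1/|z|)$, and $\Im t(z)\log|z|\to\pi$. Both expansions are uniform in $\arg z$ because they involve convergent power series in $1/z$. They also give the statement about $|F(z)|$.
\end{proof}

\section{Depth Formula}\label{sec:depth}
In this section we normalise the theta series to a function of weight $0$ in one variable and apply the residue theorem to its logarithmic derivative. We keep the setting of Section~\ref{sec:theta}.

\subsection{The Character}
For $1\leq k\leq m$ we write $F_k$, $t_k$ and $u_k$ for the functions of Proposition~\ref{prop:hyper} with $\kappa=k/N$. Note that then $s=s_k$. For $z\in\Omega$ we define
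\begin{equation*}
\Theta(z):=\theta(t_1(z),\ldots,t_m(z)),\qquad G(z):=\Theta(z)\prod_{k=1}^mF_k(z)^{-n_k/2}.
\end{equation*}
The function $G$ is analogous to the orbifold character in \cite{MS23}. One may think of it as a four-point function of twist fields in the cyclic permutation orbifold of $V_L^{\otimes N}$, but the proofs do not use this interpretation.

\begin{lem}\label{lem:growth}
As $z\to\infty$ in $\Omega$, we have $\Theta(z)=O\big((\log|z|)^{n(N-1)/2}\big)$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:hyper}\eqref{item:h3} there is a constant $C>0$ such that $\Im t_k(z)/s_k\geq y:=C/\log|z|$ for all $k$ and all large $z$. Then
\begin{equation*}
|\Theta(z)|\leq\sum_{\lambda\in a+K}\exp(-\pi y\lambda^2)=O(y^{-\dim(W)/2}).\qedhere
\end{equation*}
\end{proof}

\begin{prop}\label{prop:poly}
There is a polynomial $Q$ with $Q(0)\neq0$ and $Q(1)\neq0$ such that
\begin{equation*}
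G(z)=z^\rho(1-z)^\rho Q(z).
\end{equation*}
\end{prop}
\begin{proof}
Define $Q$ on $\Omega$ by this equation. Since $t_k(1-z)=-1/t_k(z)$ and $-\ii t_k(z)=F_k(1-z)/F_k(z)$, Proposition~\ref{prop:poisson} shows that $G(1-z)=\xi G(z)$. Hence
\begin{equation}\label{eq:symm}
Q(1-z)=\xi Q(z).
\end{equation}

By Proposition~\ref{prop:hyper}\eqref{item:h2} we have $\Theta(z)=z^\rho\Phi(z)$ on $\Omega$ with
\begin{equation*}
\Phi(z):=\sum_{\alpha\in K}e((\alpha,c))\,z^{\nu(\alpha)}\exp\Big(\frac{1}{2}\sum_{k=1}^m\|a+\alpha\|_k^2\,u_k(z)\Big).
\end{equation*}
The exponents $\nu(\alpha)$ are non-negative integers, so every term is holomorphic on $U$. For $z\neq0$ its absolute value is
\begin{equation*}
|z|^{-\rho}\exp\Big(\frac{1}{2}\sum_{k=1}^m\|a+\alpha\|_k^2\,\big(\log|z|+\Re u_k(z)\big)\Big).
\end{equation*}
As $\log|z|+\Re u_k(z)<0$, the series converges locally uniformly on $U\setminus\{0\}$, and by the maximum principle also near $0$. Thus $\Phi$ is holomorphic on $U$. By Proposition~\ref{prop:leading} and since the $u_k(0)$ are real,
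\begin{equation*}
\Phi(0)=\sum_{\substack{\alpha\in K\\\nu(\alpha)=0}}\exp\Big(\frac{1}{2}\sum_{k=1}^m\|a+\alpha\|_k^2\,u_k(0)\Big)>0.
\end{equation*}
The sum is not empty because it contains $\alpha=0$.

The $F_k$ have no zeros in $U$. Therefore $Q=(1-z)^{-\rho}\Phi\prod_kF_k^{-n_k/2}$ extends holomorphically to $U$, and $Q(0)\neq0$. By \eqref{eq:symm} it also extends to $1-U$, and $Q(1)\neq0$. The two domains cover $\C$ and intersect in $\Omega$, so that $Q$ is entire. Lemma~\ref{lem:growth} and Proposition~\ref{prop:hyper}\eqref{item:h3} show that $Q$ grows at most polynomially on $\Omega$, and by continuity on $\C$. Hence $Q$ is a polynomial.
\end{proof}

\subsection{Depth Formula and Depth Bound}
By Propositions~\ref{prop:poly} and \ref{prop:hyper}\eqref{item:h3} the limit
\begin{equation*}
r_\infty:=-\lim_{\substack{z\to\infty\\z\in\Omega}}\frac{\log|\Theta(z)|}{\log|z|}
\end{equation*}
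exists. It is the order of vanishing of the theta series at $\infty$, while $\deg(Q)$ is the number of its zeros away from $0$, $1$ and $\infty$.

\begin{thm}[Depth Formula]\label{thm:depth}
Let $L$ be an even, unimodular lattice of rank $n$ and let $d\in L_\R$ be balanced of length $N\geq2$. Then
\begin{equation*}
\delta_L(d)=\frac{n}{2N^2}\left\lfloor\frac{N^2}{4}\right\rfloor-\frac{R}{N}
\end{equation*}
with rest term $R=\deg(Q)+r_\infty\geq0$.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:poly} the $1$-form
\begin{equation}\label{eq:form}
\frac{dG}{G}=\frac{d\Theta}{\Theta}-\sum_{k=1}^m\frac{n_k}{2}\frac{dF_k}{F_k}
\end{equation}
extends to a meromorphic form on the Riemann sphere. It has residue $\rho$ at $0$ and at $1$, and its other finite residues add up to $\deg(Q)$. The residue at $\infty$ is $-\lim\log|G(z)|/\log|z|=r_\infty-A$ where, by Proposition~\ref{prop:hyper}\eqref{item:h3},
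\begin{equation*}
A=\sum_{k=1}^m\frac{n_k}{2}\frac{k}{N}=\frac{n}{2N}\sum_{k=1}^{N-1}\min(k,N-k)=\frac{n}{2N}\left\lfloor\frac{N^2}{4}\right\rfloor.
\end{equation*}
The residue theorem gives $2\rho+\deg(Q)+r_\infty=A$, and $2\rho=N\delta_L(d)$. Finally, $r_\infty\geq0$ by Lemma~\ref{lem:growth}.
\end{proof}

For $N=2$ the variable $z$ is the modular lambda function of $t_1$, the function $F_1$ is the square of a Jacobi theta constant and $dF_1/F_1$ is given by a quasimodular Eisenstein series of weight $2$. For general $N$ the sum in \eqref{eq:form} plays the role of this Eisenstein series. It does not depend on the lattice and produces the main term.

\begin{cor}[Depth Bound]\label{cor:bound}
Let $L$ be an even, unimodular lattice of rank $n$ and let $d$ be balanced of length $N\geq2$. Then
\begin{equation*}
\delta_L(d)\leq\begin{cases}n/8&\text{if $N$ is even,}\\(1-1/N^2)\,n/8&\text{if $N$ is odd.}\end{cases}
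\end{equation*}
\end{cor}

As an example we consider the two types of holes of $E_8$. A deep hole has depth $1$ and is the centre of a cross-polytope, so that we can take $N=2$ and find $R=0$. A shallow hole has depth $8/9$ and is the centre of a regular simplex. Here $N=9$ gives $R=8/9$.

The bound fails for the odd lattice $\Z^n$ with $d=(1/2,\ldots,1/2)$ and $N=2$. In this case Lemma~\ref{lem:even} does not hold and the theta series vanishes identically.

\section{Covering Radii}\label{sec:cov}
We now apply the depth bound to deep holes and prove the remaining theorems stated in the introduction.

\subsection{Even Lattices}
\begin{thm}[Covering Bound]\label{thm:main}
Let $L$ be an even, unimodular lattice of rank $n$. Then $\mu(L)^2\leq n/8$.
\end{thm}
\begin{proof}
A deep hole is balanced by Proposition~\ref{prop:balanced}, and Corollary~\ref{cor:bound} applies.
\end{proof}

In particular, all Niemeier lattices have covering radius at most $\sqrt{3}$.

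\begin{thm}\label{thm:even}
Let $L$ be an even lattice of rank $n$. Then $\mu(L')^2\leq n/8$. Equality holds if $L$ contains $n$ pairwise orthogonal roots.
\end{thm}
\begin{proof}
Let $\Lambda\subseteq(L')^8$ be as in Proposition~\ref{prop:zarhin} and $x\in L_\R$. Theorem~\ref{thm:main} gives
\begin{equation*}
8\,\delta_{L'}(x)\leq\delta_\Lambda(x,\ldots,x)\leq\frac{8n}{8}=n.
\end{equation*}
If $\beta_1,\ldots,\beta_n\in L$ are pairwise orthogonal roots, then $L'\subseteq\bigoplus_{i=1}^n\Z\beta_i/2$. The point $(\beta_1+\ldots+\beta_n)/4$ has squared distance $n/8$ from the latter lattice, so that $\mu(L')^2\geq n/8$.
\end{proof}

The bound is thus attained in every rank by $A_1^n$. For $8\mid n$ it is attained by $E_8^{n/8}$, and more generally by the even, unimodular lattice that Construction~A associates with any doubly-even, self-dual binary code. We do not know whether there are further even, unimodular lattices with $\mu(L)^2=n/8$.

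\subsection{Integral Lattices}
Let $L$ be an integral lattice. A vector $\chi\in L'$ is a \emph{characteristic covector} if $(\chi,\alpha)=\alpha^2\bmod2$ for all $\alpha\in L$. Let $\sigma(L)$ be the minimal norm of such a vector. If $L$ is unimodular of rank $n$, then $\sigma(L)=n\bmod8$ and $\sigma(L)\leq n$ \cite{Elk95}.

\begin{thm}\label{thm:odd}
Let $L$ be an integral lattice of rank $n$ and $\chi$ a characteristic covector. Then
\begin{equation*}
\delta_{L'}(x)+\delta_{L'}(x+\chi/2)\leq\frac{n}{4}
\end{equation*}
for all $x\in L_\R$, and
\begin{equation*}
\mu(L')^2\leq\frac{n+\sigma(L)}{8}.
\end{equation*}
The second bound is attained by $\Z^r\oplus E_8^k$ for all $r,k\geq0$.
\end{thm}
\begin{proof}
Let $M$ be the sublattice of vectors of even norm in $L\oplus L$. Then $M'$ is the union of $L'\oplus L'$ and its translate by $(\chi/2,\chi/2)$. Since $\chi\in L'$, the point $(x,x+\chi/2)$ has squared distance $\delta_{L'}(x)+\delta_{L'}(x+\chi/2)$ from each of these two sets. The first inequality now follows from Theorem~\ref{thm:even} for the even lattice $M$ of rank $2n$.

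Choose $\chi$ with $\chi^2=\sigma(L)$ and let $y$ be a shortest vector in $x+\chi/2+L'$. Both vectors $y\pm\chi/2$ lie in $x+L'$, and the mean of their norms is $y^2+\sigma(L)/4$. Hence $\delta_{L'}(x)-\delta_{L'}(x+\chi/2)\leq\sigma(L)/4$. Adding this to the first inequality gives the second.

The lattice $\Z^r\oplus E_8^k$ has $n=r+8k$, $\sigma=r$ and $\mu^2=r/4+k$.
\end{proof}

\subsection{Twisted Modules}
Let $L$ be an even, unimodular lattice of rank $n$ and $V_L$ the associated holomorphic vertex operator algebra. For an automorphism $g$ of finite order let $V_L(g)$ be the irreducible $g$-twisted module.

Up to conjugacy, $g$ is the product of a standard lift of an isometry $\omega$ of $L$ and an inner automorphism $\sigma_h=\exp(2\pi\ii h_0)$ with $h\in L^\omega\otimes_\Z\Q$, where $L^\omega$ is the fixed-point sublattice (see \cite{HM22}). Suppose that $\omega$ has characteristic polynomial $\prod_t(x^t-1)^{b_t}$. The orthogonal projection of $L$ to the fixed space is $(L^\omega)'$. Hence the conformal weight of $V_L(g)$ is (see \cite{MS23}, Section~3.1)
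\begin{equation}\label{eq:weight}
\rho(V_L(g))=\frac{1}{24}\sum_tb_t\Big(t-\frac{1}{t}\Big)+\frac{1}{2}\delta_{(L^\omega)'}(h),
\end{equation}
where the last term is zero if $L^\omega=\{0\}$.

\begin{thm}\label{thm:voa}
Let $L$ be an even, unimodular lattice of rank $n$ and $g$ an automorphism of $V_L$ of finite order. Then $\rho(V_L(g))\leq n/16$. Equality holds if $g$ is a lift of $-1$.
\end{thm}
\begin{proof}
Let $e(x_1),\ldots,e(x_n)$ with $0\leq x_i<1$ be the eigenvalues of $\omega$ and $r$ the rank of $L^\omega$. Because $\sum_{j=0}^{t-1}(j/t)(1-j/t)=(t-1/t)/6$, the first term in \eqref{eq:weight} equals
\begin{equation*}
\frac{1}{4}\sum_{i=1}^nx_i(1-x_i)\leq\frac{n-r}{16}.
\end{equation*}
The second term is at most $r/16$ by Theorem~\ref{thm:even} for the even lattice $L^\omega$. For $\omega=-1$ all $x_i$ are equal to $1/2$.
\end{proof}

\end{document}
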